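\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{itheorem}{Theorem}[section]
\newtheorem{icorollary}[itheorem]{Corollary}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{para}[theorem]{}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\GMT}{G_{\mathrm{MT}}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
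\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title{Absolute Tate cycles on abelian varieties via split primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ogus conjectured that a de Rham cycle on an abelian variety over a number field is a Hodge cycle once almost all crystalline Frobenii fix it. Tang deduced this from the Mumford--Tate conjecture for abelian varieties over $\bQ$ with connected monodromy, and proved it for several families over other fields. We give one short proof of these results, which shows that the Mumford--Tate conjecture implies Ogus' conjecture over every number field. It rests on a sharp bound for the density of primes at which a subspace of a Lie algebra is closed under $p$-th powers. The bound comes from an auxiliary polynomial vanishing at torsion points.
\end{abstract}
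\maketitle

\section{Introduction}

\subsection{Ogus' conjecture and earlier work}
Let $A$ be an abelian variety over a number field $K$. A tensor on its de Rham cohomology is an \emph{absolute Tate cycle} if it is fixed by the crystalline Frobenius $\varphi_v$ at almost every finite place $v$. Hodge cycles have this property, and \emph{Ogus' conjecture} \cite{Ogus} says that there are no others. Its $\ell$-adic counterpart is the \emph{Mumford--Tate conjecture}: the Zariski closure $G_\ell$ of the image of Galois on $H^1_{\text{\'et}}(A_{\Qb},\bQ_\ell)$ should have the Mumford--Tate group as its identity component.

Ogus settled the case of complex multiplication. For cycles in $\End(H^1_{\mathrm{dR}}(A))$ the conjecture follows from Bost's algebraicity theorem \cite[Thm.~2.3]{B01}; see \cite[7.4.3]{Andre} and \cite[Thm.~6.4]{B06}. The closest earlier work is that of Tang \cite{Tang}. She showed that the Mumford--Tate conjecture implies Ogus' conjecture if $K=\bQ$ and $G_\ell$ is connected, and treated several families over other fields by separate arguments. Kahn \cite{Kahn} later proved the conjecture for products of elliptic curves.

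\subsection{The main results}

\begin{itheorem}\label{main}
Let $A$ be an abelian variety over a number field. If the Mumford--Tate conjecture holds for $A$, then the absolute Tate cycles of $A$ are exactly its Hodge cycles.
\end{itheorem}

This contains \cite[Thm.~1.1]{Tang}. Known cases of the Mumford--Tate conjecture give the following corollary. It contains \cite[Thms.~1.2 and 4.2.9]{Tang}, and puts no condition on $K$.

\begin{icorollary}\label{cases}
Ogus' conjecture holds for an abelian variety $A$ over a number field in each of these cases:
\begin{enumerate}
\item $\dim A=1$, or $A$ has complex multiplication;
\item $A$ is geometrically simple of prime dimension;
\item $\End(A_{\Qb})=\bZ$, and $2\dim A$ is neither a $k$-th power nor equal to $\binom{2k}{k}$ for any odd $k>1$.
\end{enumerate}
\end{icorollary}

The main step is the following inequality. Call a subspace $U$ of the Lie algebra of a connected commutative algebraic group $G$ over $K$ \emph{dense} if it lies in the Lie algebra of no proper algebraic subgroup of $G_{\Qb}$. Call it \emph{$p$-closed} if its reduction at every place above $p$ is stable under the $p$-th power map on invariant derivations.

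\begin{itheorem}\label{density}
Let $G$ be an extension of an abelian variety $B$ by a vector group, over a number field $K$. Let $U\subset\Lie G$ be a dense $K$-subspace which is $p$-closed for all $p$ in a set of rational primes of natural density $\beta$. Then
\[
\dim G-\dim U\le 2(1-\beta)\dim B.
\]
\end{itheorem}

\subsection{The strategy of the proof}
As in \cite{Tang}, we compare the stabilizer of an absolute Tate cycle with the Mumford--Tate group. Serre's Frobenius tori show that the two have the same rank. By a lemma of Zarhin, it remains to compare the centralizers of their identity components. The difficulty is that Frobenius tori give information only at the primes that split completely in $K$, and these have density $1/[K:\bQ]$ when $K$ is Galois.

The algebraicity criterion \cite[Thm.~5.1.5]{Tang}, which builds on Bost, Gasbarri \cite{Gas} and Herblot \cite{Her}, gives Theorem~\ref{density} with $\dim G$ in place of $\dim B$. That bound is empty for $\beta\le 1/2$, so the other primes have to be studied too. For a universal vector extension, Theorem~\ref{density} reads $\beta\le\dim U/\dim G$. This has content for every $\beta>0$, and the split primes suffice. We may therefore enlarge $K$ at will, and no case distinction is needed.

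In particular we do not use Weil restriction, Albert's classification, Serre--Tate theory, $p$-adic Hodge theory, the theorems of Noot and Kisin, or the classification of Mumford--Tate pairs, beyond whatever enters the classical results quoted below. Reductivity follows from a remark on $\mathfrak{sl}_2$. We do not use Bost's theorem, slope inequalities or Nevanlinna theory either. In their place we prove Theorem~\ref{density} in full from Siegel's lemma, the product formula and Philippon's zero estimate, a standard geometric tool that \cite{Tang} does not need. The key point is that if a polynomial vanishes to order $\tau$ along $U$ at all $n$-torsion points, then its derivatives of order $\tau$ there are divisible by about $n^\tau$.

The outline of that proof, including the passage to an extremal quotient, is classical in transcendence theory; compare \cite{Wus}. The estimate at $p$-closed primes is the one behind \cite{CC} and \cite{B01}, and weighting it by a density follows \cite{Her}. Our passage to a power of $A$ in \S\ref{stable} resembles the diagonal trick of Xie and Yang \cite{XY} in the $\ell$-adic setting. We do not discuss Tang's separate result \cite[Thm.~1.3]{Tang} on what holds without the Mumford--Tate conjecture.

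\subsection*{Organization of the paper}
Section~\ref{sec2} applies Theorem~\ref{density} to subspaces of $H^1_{\mathrm{dR}}(A)$. Section~\ref{sec3} deduces Theorem~\ref{main} and Corollary~\ref{cases}. Section~\ref{sec4}, which is independent of the other two, proves Theorem~\ref{density}.

\subsection*{Notation and conventions}
Number fields lie in $\Qb\subset\bC$. Density means natural density, with places ordered by norm; thus the places of degree one have density one. Reductions are taken in a model over some $\cO_K[1/\Delta]$. Up to finitely many $p$, being $p$-closed is independent of the model, and is preserved by extending $K$, by taking images under homomorphisms, and by shrinking $G$ to a subgroup whose Lie algebra contains $U$.

We put $V=H^1_{\mathrm{dR}}(A/K)$, $F=\Fil^1V$ and $V^{a,b}=V^{\otimes a}\otimes(V^\vee)^{\otimes b}$. A polarization realizes the Tate twists inside these spaces. The universal vector extension of an abelian variety $B$ is $E(B)$. Numbering in \cite{Tang} refers to the arXiv version.

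\section{Absolute Tate cycles and Frobenius-stable subspaces}\label{sec2}
We recall the basic facts on cycles in \S\ref{cycles}. In \S\ref{stable} we prove the statement that replaces Bost's theorem.

\subsection{Absolute Tate cycles and Hodge cycles}\label{cycles}
Let $L/K$ be finite, and let $v$ be a place of $L$ of good reduction, unramified over $\bQ$. Comparison with crystalline cohomology gives a semilinear automorphism $\varphi_v$ of $V^{a,b}\otimes_KL_v$. It is linear if $v$ has degree one.

\begin{defn}
An \emph{absolute Tate cycle} is an element of some $V_L^{a,b}$ fixed by almost all $\varphi_v$. A \emph{Hodge cycle} is an element of $V^{a,b}_\bC$ corresponding to a rational Betti tensor of type $(0,0)$.
\end{defn}

\begin{theorem}[{\cite[Thm.~2.11]{Del}, \cite[Thm.~4.14]{Ogus}, \cite{Bla}}]\label{hodge}
Every Hodge cycle is defined over a number field and is an absolute Tate cycle.
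\end{theorem}

The Mumford--Tate group is connected and reductive. It is the stabilizer of finitely many Hodge cycles, and its invariant tensors are spanned by Hodge cycles \cite[\S3]{Del}. By Theorem~\ref{hodge} we may view it as a subgroup $\GMT\subset\GL(V_{\Qb})$. It commutes with $\End(A_{\Qb})$. It preserves up to scalars the symplectic form of a polarization, for which $F$ is isotropic.

\subsection{Subspaces stable under Frobenius at split primes}\label{stable}

\begin{para}\label{uve}
We use three standard facts on universal vector extensions; see \cite[Ch.~I]{MM}. First, every homomorphism from $E(B)$ to a vector group is zero. Second, $\Lie E(B)\otimes\bC=H_1(B(\bC),\bC)$ and $\Lie E(A^\vee)=V$ functorially, and $F$ is the Lie algebra of the vector part of $E(A^\vee)$. Third, the last identification holds integrally at places of good reduction, and there the reduction of $\varphi_v$ is the $p$-th power map.\footnote{The $p$-th power map is the differential of the Verschiebung. The group $E(A^\vee)$ classifies line bundles with integrable connection on $A$, and its Verschiebung is pull-back along the Frobenius of $A$. The same fact underlies \cite[7.4.3]{Andre} and \cite[Thm.~6.4]{B06}.}
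\end{para}

\begin{proposition}\label{subspace}
Assume that $K/\bQ$ is Galois. Let $U\subset V$ be a subspace, not contained in $F$, such that $U\otimes K_v$ is stable under $\varphi_v$ for a set of places $v$ of density one. Then $U_{\Qb}$ contains a nonzero $\GMT$-stable subspace.
\end{proposition}

\begin{proof}
Put $r=[K:\bQ]$ and $C=A^\vee\otimes_\bZ\cO_K\cong(A^\vee)^r$. The ring $\cO_K$ acts on $C$, hence on $\Lie E(C)=V\otimes_\bQ K\cong V^r$ through the second factor. The subspace on which every $a\in\cO_K$ acts as the scalar $a$ is the image of an injection
\[
\iota:V\to V^r,\qquad x\mapsto(\theta_1x,\dots,\theta_rx),
\]
where the $\theta_i\in K$ are the coordinates of the corresponding idempotent of $K\otimes_\bQ K$.

Let $\cP$ be the set of primes $p$ that split completely in $K$ and for which $U$ is $\varphi_v$-stable at all $v\mid p$. It has density $1/r$. For almost all $p\in\cP$, the subspace $U$ is $p$-closed by \ref{uve}. So is $\iota U$, because $\theta_i^p\equiv\theta_i$ modulo every $v\mid p$.

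Let $B\subset C$ be the smallest abelian subvariety whose Lie algebra contains the image of $\iota U$. By uniqueness it is defined over $K$, and it is nonzero since $U\not\subset F$. For nonzero $a\in\cO_K$ we have $a\iota U=\iota U$, so $aB\supset B$ and hence $aB=B$. Thus $H_1(B(\bC),\bQ)$ is a $K$-vector space. It follows that the $r$ eigenspaces of $\cO_K$ on $W=\Lie E(B)\subset V^r$ have the same dimension:
\begin{equation}\label{eigen}
\dim(W\cap\iota V)=\tfrac1r\dim W>0.
\end{equation}

Let $G\subset E(C)$ be the sum of the image of $E(B)$ and the vector group $(W+\iota U)\cap F^r$. It is an extension of $B$ by a vector group. Since $\iota U\subset W+F^r$, its Lie algebra is $W+\iota U$. The subspace $\iota U$ is dense in $G$. Indeed, if $\iota U\subset\Lie H$ for a subgroup $H\subset G_{\Qb}$, then $H$ maps onto $B$, so $G/H$ is a vector group. Hence $H$ contains the image of $E(B)$, and $H=G$.

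Theorem~\ref{density} now gives
\[
\dim W-\dim(W\cap\iota U)=\dim G-\dim\iota U\le(1-\tfrac1r)\dim W.
\]
By \eqref{eigen} this forces $W\cap\iota U=W\cap\iota V$, that is, $0\ne\iota^{-1}(W)\subset U$. By Poincar\'e reducibility, $W$ is the image of an element of $\End(C)\otimes\bQ=M_r(\End(A^\vee)\otimes\bQ)$. So $W$ is stable under the diagonal action of $\GMT$, and $\iota^{-1}(W)$ is $\GMT$-stable.
\end{proof}

\begin{rem}
If $\End(A_{\Qb})=\bZ$ and $U=V$, then $B=C$ and equality holds above. So Theorem~\ref{density} is sharp.
\end{rem}

\section{Frobenius tori and the proof of the main theorem}\label{sec3}
In this section $A$ satisfies the Mumford--Tate conjecture and $s$ is an absolute Tate cycle. Let $G_s$ be the identity component of the stabilizer of $s$ in $\GMT$. We show in \S\ref{tori} that $G_s$ is reductive of maximal rank, and in \S\ref{pf} that $G_s=\GMT$.

\subsection{The stabilizer of a cycle}\label{tori}

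\begin{theorem}[{Serre; see \cite[Cor.~3.8]{Chi92}}]\label{serre}
Suppose that $G_\ell$ is connected, as it is over every sufficiently large number field. For a set of places $v$ of density one, the Frobenius at $v$ generates a Zariski dense subgroup of a maximal torus of $G_\ell$.
\end{theorem}

\begin{lemma}\label{Gs}
The group $G_s$ is reductive and contains a maximal torus of $\GMT$. Over every sufficiently large number field $L$, we have $\varphi_v\in G_s(L_v)$ for a set of places $v$ of density one.
\end{lemma}

\begin{proof}
Take $L$ so large that $G_\ell$ is connected, and that $s$ and finitely many Hodge cycles cutting out $\GMT$ are defined over $L$. Let $v$ be a place of degree one as in Theorem~\ref{serre}, at which $\varphi_v$ fixes all these cycles. By Katz and Messing \cite{KM}, $\varphi_v$ has the same characteristic polynomial as the $\ell$-adic Frobenius. Its eigenvalues therefore generate a free abelian group whose rank is that of $G_\ell$, hence that of $\GMT$. So the Zariski closure of $\varphi_v^\bZ$ is the product of a torus of this rank and a unipotent group. It is connected, hence contained in $G_s$. This proves everything except reductivity.

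Let $T\subset G_s$ be a maximal torus. Then $\Lie G_s$ is the sum of $\Lie T$ and those root spaces $\mathfrak g_\alpha$ of $\GMT$ that kill $s$. If $\mathfrak g_\alpha$ kills $s$, then $s$ is a highest weight vector of weight zero for the corresponding $\mathfrak{sl}_2$, so $\mathfrak g_{-\alpha}$ kills $s$ too. If the unipotent radical of $G_s$ were nontrivial, its Lie algebra would contain some $\mathfrak g_\alpha$. Being an ideal, it would contain the nonzero subspace $[\mathfrak g_\alpha,\mathfrak g_{-\alpha}]$ of $\Lie T$, which is impossible.
\end{proof}

\subsection{The proofs of Theorem~\ref{main} and Corollary~\ref{cases}}\label{pf}

\begin{lemma}[{Zarhin \cite[\S5, Key Lemma]{Zar}}]\label{zarhin}
Two connected reductive groups $H_1\subset H_2\subset\GL(V_{\Qb})$ with the same rank and the same centralizer in $\End(V_{\Qb})$ are equal.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{main}]
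We claim that every irreducible $\GMT$-submodule $V'\subset V_{\Qb}$ is irreducible under $G_s$.

Suppose first that $V'\not\subset F_{\Qb}$. As $G_s$ is reductive, some irreducible $G_s$-submodule $U\subset V'$ is not contained in $F_{\Qb}$. Enlarge $K$ so that it is Galois over $\bQ$, the subspace $U$ is defined over $K$, and Lemma~\ref{Gs} applies with $L=K$. By Proposition~\ref{subspace}, $U$ contains a nonzero $\GMT$-submodule. Hence $U=V'$.

If $V'\subset F_{\Qb}$, then its orthogonal $V'^\perp$ for a polarization contains $F_{\Qb}$. Let $V''$ be a $\GMT$-stable complement of $V'^\perp$. It is the dual of $V'$ twisted by a character, and it is not contained in $F_{\Qb}$. By the first case $V''$ is irreducible under $G_s$, hence so is $V'$. This proves the claim.

Non-isomorphic irreducible $\GMT$-modules have different characters on a maximal torus, so they remain non-isomorphic under $G_s$. By Schur's lemma the two groups have the same centralizer, and Lemma~\ref{zarhin} gives $G_s=\GMT$.

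Thus $s=\sum c_ih_i$ with linearly independent Hodge cycles $h_i$ and with $c_i\in\Qb$. For almost all places $v$ of a field of definition, the semilinear map $\varphi_v$ fixes $s$ and the $h_i$, so the Frobenius automorphism at $v$ fixes the $c_i$. Almost all primes therefore split completely in $\bQ(c_i)$. Hence $c_i\in\bQ$, and $s$ is a Hodge cycle. The converse is Theorem~\ref{hodge}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cases}]
The Mumford--Tate conjecture is known in each case. For (1) see \cite{Ser68} and \cite{Poh}. For (3), which includes prime dimension with $\End(A_{\Qb})=\bZ$, see \cite[Thm.~5.14]{Pink}. For the rest of (2) see \cite{BGK} and \cite[Thm.~3.1]{Chi91}.
\end{proof}

\begin{rem}
We enlarged $K$ to make $U$ rational. This is not possible in the proof of \cite[Prop.~4.2.4]{Tang}, where $[K:\bQ]$ is constrained, and the permutation argument there appears to require that the projectors onto the irreducible summands be defined over $K$. The proof above needs no such rationality.
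\end{rem}

\section{The density inequality and its proof}\label{sec4}
Let $G$, $B$, $U$ be as in Theorem~\ref{density}. Write $\pi:G\to B$ for the projection and $G_0$ for its kernel, and put
\[
m=\dim G,\qquad d=\dim U,\qquad g=\dim B.
\]
Since $G_0$ is uniquely divisible, $\pi$ identifies the torsion subgroups $G[n]$ and $B[n]$, of order $n^{2g}$. We set up notation in \S\ref{setup}, prove the local estimates in \S\ref{local}, and conclude in \S\ref{end}.

\subsection{A projective model and two standard tools}\label{setup}

\begin{para}
We use Serre's compactification \cite{Ser79}. Let $X\to B$ be the projective completion of the affine bundle $\pi$, and let $Z=X\setminus G$ be the divisor at infinity. The translation action of $G$ extends to $X$, so $\Lie G$ acts on $X$ by commuting vector fields. Multiplication by $n\geq1$ extends to $X$, with $[n]^*Z=Z$. Choose a very ample $\cL$ on $B$ such that $\pi^*\cL\otimes\cO(Z)$ is very ample. Embed $X$ in $\bP^N$ by a basis $x_0,\dots,x_N$ of the sections of this bundle that contains a basis of $H^0(B,\cL)$.

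The chart $x_j\ne0$ of $X$ has coordinates $t=(x_i/x_j)_i$. Choose a basis $u_1,\dots,u_d$ of $U$, scaled so that in every chart each $u_at_i$ is a polynomial in $t$ over $\cO_K$. For $k\in\bN^d$ put $u^k=\prod u_a^{k_a}$ and $|k|=\sum k_a$. For a form $P\in\bZ[x_0,\dots,x_N]$ of degree $D$, put $P_j=P/x_j^D$. Let $\|P\|$ be its length, the sum of the absolute values of its coefficients. By induction on $|k|$, the function $u^kP_j$ is a polynomial in $t$ over $\cO_K$ with
\begin{equation}\label{deriv}
\text{degree}\le D+c|k|,\qquad\text{length}\le\|P\|\,\bigl(c(D+|k|)\bigr)^{|k|}
\end{equation}
in every complex embedding. Here $c$ is independent of $P$, $D$ and $k$. We say that $P$ has \emph{order $\ge\tau$} at a point $Q$ with $x_j(Q)\neq0$ if $u^kP_j(Q)=0$ for $|k|<\tau$. This does not depend on $j$.
\end{para}

\begin{para}
Choose a positive multiple $\Delta$ of the discriminant of $K$ such that these data spread out over $\cO_K[1/\Delta]$. That is, $B$ becomes an abelian scheme, $G$ an extension of it by a vector group, and $X$ its projective completion. The $x_i$ give a closed immersion, those in $H^0(B,\cL)$ generate $\cL$, and the $u_a$ span a direct summand of the Lie algebra.

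Fix a prime $\ell\nmid\Delta$, and let $h$ be the absolute logarithmic Weil height on $\bP^N$. Then
\begin{equation}\label{height}
h(Q)=O(\kappa)\qquad\text{for }\kappa\ge1\text{ and }Q\in G[\ell^\kappa].
\end{equation}
Indeed, $h=h_\cL\circ\pi+h_Z+O(1)$. The first term is bounded on torsion points. For the second, apply $h_Z(\ell Q)=h_Z(Q)+O(1)$ a total of $\kappa$ times.
\end{para}

\begin{lemma}[Siegel's lemma \cite{BV}]\label{siegel}
Consider a $\Gal(\Qb/\bQ)$-stable set of $e$ linear forms over $\Qb$ in $M>e$ variables, each of height at most $\eta$. They have a common zero $y\in\bZ^M\setminus\{0\}$ with $\log\max|y_i|\le\frac e{M-e}(\eta+\log M)$.
\end{lemma}

This is the Bombieri--Vaaler bound for the space of common zeros. That space is defined over $\bQ$, and has height at most $e(\eta+\log M)$ by Hadamard's inequality.

\begin{theorem}[{Philippon's zero estimate \cite[Thm.~2.1]{Phi}}]\label{zero}
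There is a constant $c'$, depending only on $G\subset\bP^N$, with the following property. Let $P$ be a form of degree $D$, not identically zero on $G$, of order $\ge\tau\ge1$ at every point of a finite subgroup $\Sigma\subset G(\Qb)$. Then there is a connected algebraic subgroup $H\subsetneq G_{\Qb}$ with
\[
\tau^{\dim U/(U\cap\Lie H)}\cdot\#\bigl((\Sigma+H)/H\bigr)\le c'D^{\dim G/H}.
\]
\end{theorem}

\subsection{Leading terms at torsion points}\label{local}
Let $n=\ell^\kappa$. For a place $w$ of $K_n=K(G[n])$, let $|\cdot|_w$ extend the usual real or $p$-adic absolute value of $\bQ$.

\begin{lemma}\label{estimates}
Let $P\in\bZ[x_0,\dots,x_N]$ be a form of degree $D$, of order $\ge\tau$ at every point of $G[n]$. Let $Q\in G[n]$ and $|k|=\tau$. For a place $w$ of $K_n$, choose $j$ with $|x_j(Q)|_w$ maximal and put $\rho_w=|u^kP_j(Q)|_w$. Then:
\begin{enumerate}
\item $\rho_w\le\|P\|\,(c(D+\tau))^\tau$ if $w$ is archimedean, and $\rho_w\le1$ otherwise;
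\item $\rho_w\le p^{\,d-\tau/p}$ if $w\mid p$, where $p\nmid\Delta$ and $U$ is $p$-closed;
\item $\rho_w\le\ell^\tau n^{D-\tau}$ if $w\mid\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from \eqref{deriv}, since $|t_i(Q)|_w\le1$ for all $i$.

(2) Let $v$ be the place of $K$ below $w$. The $j$-th chart of the model of $X$ over $\cO_v$ has coordinate ring $\cO_v[t]$. By hypothesis there are $u_a'\in\sum_b\cO_vu_b$ with $u_a^p=u_a'$ on the special fibre of $G$, hence on that of $X$. As $p$ is a uniformizer, $u_a^p-u_a'$ maps $\cO_v[t]$ into $p\cO_v[t]$. Write $k_a=pe_a+r_a$ with $0\le r_a<p$. The operator
\[
\prod_a(u_a^p-u_a')^{e_a}u_a^{r_a}
\]
is $u^k$ plus a combination of the $u^{k'}$ with $|k'|<\tau$. Applied to $P_j$ and evaluated at $Q$, it therefore gives $u^kP_j(Q)$. This number is thus divisible by $p^{\sum e_a}$, and $\sum e_a\ge\tau/p-d$.

(3) The idea is to divide a small piece of $\exp(U)$ by $n$, and to use that $[n]$ is flat on the abelian scheme $B$. Let $K_w$ be the completion of $K_n$ and $\cO_w$ its ring of integers. Put $R=\cO_w[[z_1,\dots,z_d]]$ and $I=(z_1,\dots,z_d)$. Since $\ell^i/i!\in\bZ_\ell$ for all $i$, Taylor's formula defines a point
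\[
\gamma=\exp\Bigl(\ell\sum z_au_a\Bigr)\in G(R).
\]
Let $\Spec S\to\Spec R$ be the pull-back of $[n]:B\to B$ along $\pi\gamma$. Then $S$ is a finite free $R$-module, and there is a tautological point $y\in B(S)$ with $ny=\pi\gamma$. A torsor under a vector group over an affine scheme is trivial, so $y$ lifts to $\tilde y\in G(S)$. We have $\gamma-n\tilde y\in G_0(S)\cong S^{m-g}$, and the point
\[
\delta=\tilde y+\tfrac1n(\gamma-n\tilde y)\in G(S[1/\ell])
\]
satisfies $n\delta=\gamma$.

As $S$ is semilocal, we may trivialize $y^*\cL$. Each $x_i$ then becomes an affine-linear function on the fibre $\tilde y+G_0$, with coefficients in $S$. Hence
\[
s_i:=n\,x_i(\delta)\in S.
\]
The $s_i$ are homogeneous coordinates of $\delta$. The ideal they generate contains $n$, because the $x_i$ that lie in $H^0(B,\cL)$ generate $\cL$.

In characteristic zero $[n]$ is \'etale on $B$ and on $G$. Therefore
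\[
(S/I^{\tau+1}S)[1/\ell]=\prod_{Q'\in G[n]}K_w[z]/(z)^{\tau+1},
\]
and on the factor indexed by $Q'$ we have $\delta=Q'+\exp(\frac\ell n\sum z_au_a)$. The hypothesis on $P$ now says that $P(s_0,\dots,s_N)$ is zero in $(S/I^\tau S)[1/\ell]$. But $S/I^\tau S$ is free over $\cO_w$, so
\[
P(s_0,\dots,s_N)=\sum_{|k'|=\tau}f_{k'}z^{k'}\qquad\text{with }f_{k'}\in S.
\]
For $f\in S$, let $f(Q)$ be its constant term on the factor indexed by $Q$. It lies in $\cO_w$, since $S/IS$ is finite over $\cO_w$. Comparing the coefficients of $z^k$ on this factor gives
\[
f_k(Q)=s_j(Q)^D\Bigl(\frac\ell n\Bigr)^{\tau}\,\frac{u^kP_j(Q)}{k!}.
\]
Here $|f_k(Q)|_w\le1$ and $|s_j(Q)|_w=\max_i|s_i(Q)|_w\ge|n|_w=1/n$. The bound follows.
\end{proof}

\subsection{The proof of Theorem~\ref{density}}\label{end}
Let $\cP$ be the given set of primes, with the divisors of $\ell\Delta$ removed.

\emph{Step 1: an extremal quotient.} Let $H\subset G_{\Qb}$ be a connected subgroup. Then $G/H$ is an extension of $B/\pi(H)$ by a vector group, and the image of $U$ again satisfies the hypotheses of the theorem over a finite extension of $K$. Let $m_H$, $d_H$, $g_H$ be the corresponding dimensions. By density, $d_H\ge1$ if $H\ne G$. Also $d_H=m_H$ if $g_H=0$, because every subspace of a vector group is a subgroup. In particular the theorem holds if $g=0$.

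Otherwise let $\nu$ be the largest value of $(m_H-d_H)/2g_H$ with $g_H>0$. It suffices to prove that $\nu\le1-\beta$, and we may assume that $\nu>0$. Replace $G$ by a quotient attaining $\nu$, and make the choices of \S\ref{setup} for this quotient. Then
\begin{equation}\label{extremal}
m-d=2g\nu\ge1,\qquad m_H-d_H\le2g_H\nu\quad\text{for all }H.
\end{equation}

\emph{Step 2: the auxiliary polynomial.} For an integer $\kappa\to\infty$, put
\[
n=\ell^\kappa,\qquad D=\lceil n^{1/\nu}\kappa^{d+1}\rceil,\qquad T=\kappa D.
\]
Implied constants are independent of $\kappa$. Note that $\log T=O(\kappa)$.

Choose $m+1$ of the $x_i$ that are algebraically independent in the homogeneous coordinate ring of $X$. We seek a form $P$ of degree $D$ in these variables, of order $\ge T$ on $G[n]$. There are $\binom{D+m}m\ge D^m/m!$ unknown coefficients. The conditions are $u^kP_j(Q)=0$ for $Q\in G[n]$ and $|k|<T$, where $j$ is the least index with $x_j(Q)\ne0$. They form a $\Gal(\Qb/K)$-stable set. By \eqref{extremal} we have $D^{m-d}\ge n^{2g}\kappa^{d+1}$, so their number is at most
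\[
n^{2g}T^d\le D^m/\kappa.
\]
Adding their conjugates over $\bQ$ multiplies this number by at most $[K:\bQ]$. Each condition has height $O(\kappa T)$, by \eqref{deriv} and \eqref{height}. For large $\kappa$, Lemma~\ref{siegel} gives a nonzero solution $P$ with integer coefficients and
\[
\log\|P\|=O(T).
\]
By the choice of variables, $P$ does not vanish identically on $G$.

\emph{Step 3: its exact order.} Suppose that $P$ has order $\ge\tau$ on $G[n]$, with $\tau\ge T$. The group $G[n]=B[n]$ maps onto the $n$-torsion of every $B/\pi(H)$. So Theorem~\ref{zero} gives $H\ne G$ with $\tau^{d_H}n^{2g_H}\le c'D^{m_H}$. By \eqref{extremal},
\[
\tau/D\le(\tau/D)^{d_H}\le c'(D^\nu/n)^{2g_H}\le\kappa^{O(1)}.
\]
Hence there is a largest such $\tau$. We fix it, and note that
\begin{equation}\label{order}
\log n=(\nu+o(1))\log\tau.
\end{equation}

\emph{Step 4: the product formula.} By maximality of $\tau$, there are $Q=(q_0:\dots:q_N)\in G[n]$, with $q_i\in K_n$, and $k$ with $|k|=\tau$, such that $\xi=q_j^D\,u^kP_j(Q)$ is nonzero. By Leibniz's rule, $\xi$ is the same for all $j$ with $q_j\ne0$. Thus $\rho_w=|\xi|_w/\max_i|q_i|_w^D$ at every place $w$. The product formula and \eqref{height} give
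\[
\sum_w\frac{[K_w:\bQ_w]}{[K_n:\bQ]}\log\rho_w=-Dh(Q)=O(T).
\]
The weights above each place of $\bQ$ add up to $1$. We bound the left side by Lemma~\ref{estimates}, using that $\log\|P\|$, $D\log n$ and $T$ are all $O(\tau)$. This yields
\[
0\le\tau\log\tau-\sum_{p\in\cP,\ p\le\tau}\Bigl(\frac\tau p-d\Bigr)\log p-\tau\log n+O(\tau).
\]
We have $\sum_{p\le\tau}\log p=O(\tau)$, and partial summation gives $\sum_{p\in\cP,\,p\le\tau}(\log p)/p=(\beta+o(1))\log\tau$. Divide by $\tau\log\tau$ and let $\kappa\to\infty$. By \eqref{order} we obtain $0\le1-\beta-\nu$. \qed

\end{document}
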